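\documentclass{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\theoremstyle{remark}
\newtheorem{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\pp}{\mathfrak p}
\newcommand{\OO}{\mathcal O}
\newcommand{\VV}{\mathcal V}
\newcommand{\ud}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\covol}{\mathrm{covol}}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bp}{\mathbf p}
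\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Dense symplectic lattices from projected Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11H31, 52C17, 14K10, 60H30}
\keywords{Symplectic lattice, Sphere packing, Siegel half-space, Buser--Sarnak invariant, Motion by mean curvature}

\begin{abstract}
We prove that for every $g$ there is a symplectic lattice in $\R^{2g}$, equivalently a principally polarized abelian variety of dimension $g$, whose sphere packing has density at least
\[
c\,g^2\,4^{-g},
\]
where $c>0$ is a universal constant. For infinitely many $g$ the density is at least $c\,g^2\log\log g\cdot 4^{-g}$. The first bound improves that of Buser and Sarnak by a factor of order $g^2$, and the second improves that of Autissier by a factor of order $g$.

The lattices are produced by a diffusion in the Siegel half-space. Each short lattice vector defines a foliation by horospheres. We damp the noise normal to these horospheres, and the remaining tangential noise lengthens the vector at a rate given by mean curvature. A matrix-valued supermartingale shows that this can be done for about $g^2$ vectors at once.
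\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Outline}
Menon and Yu~\cite{MY}, following Huang, Inauen and Menon~\cite{HIM}, studied diffusions in the Siegel half-space in which the noise tangent to a foliation and the noise normal to it have different strengths. The tangential noise creates a deterministic normal drift, which is read off from the mean curvature of the leaves. We apply this mechanism to a problem in the geometry of numbers.

Let $n=2g$. Equip $\R^n$ with its Euclidean inner product, an orthogonal complex structure $J$, and the symplectic form $\omega(x,x')=\ip{Jx}{x'}$. A lattice $\Lambda\subset\R^n$ is \emph{symplectic} if $\omega$ is integral and unimodular on $\Lambda$. Such a lattice has covolume one. The quotients $(\R^n,J)/\Lambda$ are exactly the principally polarized complex abelian varieties of dimension $g$, so symplectic lattices are parametrized by the Siegel half-space $\mathcal H=\Sp(2g,\R)/\mathrm U(g)$.

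Let $\lambda_1(\Lambda)$ be the length of a shortest nonzero vector, and let $R$ be the radius of the ball of volume one. We measure length by the logarithm of the enclosed volume,
\begin{equation}\label{eq:u}
u(x)=\log\vol\{x':|x'|\le |x|\}=n\log\frac{|x|}{R}.
\end{equation}
The density of the sphere packing associated to a symplectic lattice is then
\begin{equation}\label{eq:density}
\Delta(\Lambda)=\frac{\pi^g\lambda_1(\Lambda)^{2g}}{4^g\,g!}=4^{-g}\exp\Big(\min_{0\ne v\in\Lambda}u(v)\Big).
\end{equation}
Write $\Delta_g$ for the supremum of $\Delta(\Lambda)$ over symplectic lattices in $\R^{2g}$.

Buser and Sarnak~\cite{BS} proved that $\Delta_g\ge 2\cdot4^{-g}$, the symplectic form of the Minkowski--Hlawka theorem. They used it to show that in large genus Jacobians are far from being the densest abelian varieties. Muetzel~\cite{Muetzel} obtained a slight improvement for even $g$. Autissier~\cite{Autissier} adapted the cyclotomic lattices of Venkatesh~\cite{Venkatesh} and proved $\Delta_g\ge m\,4^{-g}$ when $g=\varphi(m)$, where $\varphi$ is Euler's function. This gives a factor $g\log\log g$ along a sparse sequence. Moustrou~\cite{Moustrou} gave an effective version. We know of no earlier lower bound for $4^g\Delta_g$ of larger order.

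For unrestricted lattices in $\R^n$ more is known. Klartag~\cite{Klartag} obtained density $cn^22^{-n}$ in every dimension. Abuya, Gargava and Zhao~\cite{AGZ} gained a further factor $\log\log n$ in infinitely many dimensions; see also~\cite{GGS} for later work on cyclotomic constructions. These constructions do not produce symplectic lattices. We show that both orders of growth are nevertheless attained by symplectic lattices.

We first explain the method for one lattice vector, then describe what goes wrong for many, and then state the results.

\subsection{Motion by curvature for one lattice vector}
Let $\pp$ be the space of symmetric matrices that anticommute with $J$, with the inner product $\Tr(HH')$. It is the tangent space of $\mathcal H$. Let $B_t$ be a standard Wiener process in $\pp$, and let $\Gamma\succeq0$ be a covariance operator on $\pp$. Consider the It\^o equation
\begin{equation}\label{eq:flow-intro}
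\ud S_t=\Big(\frac{\sqrt2}{n}\,\Gamma^{1/2}\ud B_t+\frac1{n^2}M(\Gamma)\,\ud t\Big)S_t,\qquad M(\Gamma)=\sum_i(\Gamma^{1/2}E_i)^2,
\end{equation}
where $(E_i)$ is an orthonormal basis of $\pp$. The second term keeps $S_t$ in $\Sp(2g,\R)$. When $\Gamma=I$, the image of $S_t$ in $\mathcal H$ is a Brownian motion.

Fix $v\ne0$. The level sets of $S\mapsto u(Sv)$ are horospheres in $\mathcal H$. Their unit normal is
\[
N=\frac{ee^T-(Je)(Je)^T}{\sqrt2},\qquad e=\frac{Sv}{|Sv|}.
\]
As in~\cite{MY}, give the tangential noise variance $1$ and the normal noise variance $2/\beta$, so that $\Gamma=I-(1-2/\beta)N\otimes N$. Lemma~\ref{lem:ito} below shows that $u_t=u(S_tv)$ solves
\begin{equation}\label{eq:toy}
\ud u_t=\frac12\,\ud t+\sqrt{\frac2\beta}\,\ud W_t
\end{equation}
for a real Wiener process $W_t$. The area element of the horospheres is proportional to $e^u$. Thus~\eqref{eq:toy} is the entropy ascent equation of~\cite{MY}, with entropy $u$. At $\beta=\infty$ the vector $S_tv$ grows deterministically, although $S_t$ is random and preserves volume.

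\subsection{General principles}
We would like to set $\beta=\infty$ for all short vectors of a lattice at the same time. Each vector removes one direction from the noise, and $\dim\pp=g(g+1)$. One may therefore hope to handle about $g^2$ vectors.

This dimension count is Klartag's~\cite{Klartag}. He runs a Brownian motion in the vector space of all quadratic forms and freezes the value of the form at each contact point, in the manner of Lovett and Meka~\cite{LM}. In that space the constraints are linear, and the gain comes from the concavity of $\log\det$. To bound it one needs only the \emph{number} of contact points.

In $\mathcal H$ the determinant is constant and the constraints are curved. Freezing the normal direction of a vector $e$ subtracts
\[
N^2=\tfrac12\big(ee^T+(Je)(Je)^T\big)
\]
from the matrix $M(\Gamma)$, and this matrix governs the drift of every other vector. The loss commutes with $J$. No drift along $\mathcal H$ can offset it, because $\ip{He}{e}+\ip{HJe}{Je}=0$ for $H\in\pp$. If the frozen vectors cluster in some direction, then lattice vectors in that direction stop growing. We must therefore control the \emph{directions} of the frozen vectors, in operator norm, even though the process itself selects them.

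\subsection{A new stochastic flow}
We use a finite value of $\beta$ that varies from vector to vector. The covariance in~\eqref{eq:flow-intro} is taken to be
\begin{equation}\label{eq:gamma-intro}
\Gamma=\Big(I+\sum_v c_v\,N_v\otimes N_v\Big)^{-1},
\end{equation}
where the sum is over the short lattice vectors and the weight $c_v$ is large when $v$ is in danger of becoming too short. For a single vector this is the previous example with $\beta=2(1+c_v)$.

The weights are built from a solution of the backward equation of~\eqref{eq:toy}. Up to a deterministic factor, each of them is a supermartingale. The form of~\eqref{eq:gamma-intro} implies that the quadratic variation of the matrix $\sum_v c_v\,vv^T/|v|^2$ is bounded by a multiple of that matrix. This keeps its operator norm small, and leads to the following result.

\begin{theorem}\label{thm:main}
There is a universal constant $c>0$ with the following property. Let $g\ge1$, and let $m\ge2$ be an even integer such that $\varphi(m)$ divides $g$ and $\varphi(m)\le g^{1/20}$. Then
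\[
\Delta_g\ge c\,\frac{m}{\varphi(m)}\,g^2\,4^{-g}.
\]
In particular, taking $m=2$, we have $\Delta_g\ge c\,g^2\,4^{-g}$ for every $g\geq 1$.
\end{theorem}

\begin{corollary}\label{cor:loglog}
There is a universal constant $c>0$ such that, for all large $x$, the interval $[x,x+x^{1/20}]$ contains an integer $g$ with
\[
\Delta_g\ge c\,g^2\log\log g\cdot4^{-g}.
\]
\end{corollary}

\begin{remark}
The number $\lambda_1(\Lambda)^2$ is the Buser--Sarnak invariant of the abelian variety. By~\eqref{eq:density}, in every dimension there is a principally polarized abelian variety whose invariant is at least $\pi^{-1}(c\,g^2\,g!)^{1/g}$. The bound in~\cite{BS} is $\pi^{-1}(2\,g!)^{1/g}$.
\end{remark}

\begin{remark}
The dual of a symplectic lattice $\Lambda$ is $J\Lambda$. Hence, in every even dimension $n$, there is a lattice that has density at least $cn^22^{-n}$ and is isometric to its dual.
\end{remark}

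\begin{remark}
Several ingredients come from earlier work. The separate scaling of normal and tangential noise is from~\cite{HIM,MY}. The use of constrained Brownian motion for lattice packing is from~\cite{Klartag}. Cyclotomic symmetry is from~\cite{Venkatesh,Autissier}. Its combination with Klartag's process in growing rank, which requires vectors to be balanced among the archimedean places, is from~\cite{AGZ}. The random lattices of Section~\ref{sec:initial} are a number field version of a family used in~\cite{BS}. The trace exponential in Section~\ref{sec:wellposed} is a standard tool for matrix martingales~\cite{Tropp}. The new ingredients are the covariance~\eqref{eq:gamma-intro} with its weights, and the resulting control of directions. The proof uses none of the packing theorems quoted above.
\end{remark}

\begin{remark}
The constant $c$ that we obtain is very small, and we have not tried to improve it. We make no claim that the order $g^2$ is optimal.
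\end{remark}

Section~\ref{sec:background} contains the matrix algebra and the It\^o formula that we need. The proof of Theorem~\ref{thm:main} occupies Sections~\ref{sec:flow} and~\ref{sec:initial}. The existence of the flow and the estimates for its stopping times are deferred to Section~\ref{sec:wellposed}.

\section{Background: diffusions on symplectic groups}\label{sec:background}

\subsection{Outline}
To treat all $m$ together, we replace $\Sp(2g,\R)$ by a subgroup that commutes with the $m$-th roots of unity. For $m=2$ it is the whole group, and a reader interested only in that case may put $d=k=s=1$ and $r=g$ throughout. We describe the subgroup and then compute the motion of a single vector.

\begin{notation}
Fix $m$ and $g$ as in Theorem~\ref{thm:main}, and put
\[
d=\varphi(m),\qquad r=g/d,\qquad n=2g.
\]
Then $d\le n^{1/20}$ and $r\ge n^{19/20}/2$. We assume that $n$ exceeds a universal constant, and all $o(1)$ terms are uniform in $m$. Set
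\begin{equation}\label{eq:param}
T=n^{1/10},\quad \delta=n^{-1/10},\quad \eta=n^{-1/3},\quad q=\lceil\log_2n\rceil,\quad e^{\ell_0}=\frac{mn^2}{1000\,d}.
\end{equation}
Since $m\le2d^2$, we have $\ell_0\le3\log n$. Comparison with the unit cube gives $1/2\le R\le\sqrt n/2$. We write $|\cdot|$ for Euclidean and Hilbert--Schmidt norms, and $\|\cdot\|$ for the operator norm.
\end{notation}

\subsection{Cyclotomic coordinates}
Let $K=\Q(\zeta)$, where $\zeta$ is a primitive $m$-th root of unity. Let $\OO=\Z[\zeta]$, and let $\mu_m$ be the group generated by $\zeta$. If $m=2$, put $\F=\R$ and $k=1$. Otherwise put $\F=\C$ and $k=2$. Let $s=d/k$. Choosing one embedding $K\to\F$ for each archimedean place identifies $K_\R=K\otimes_\Q\R$ with $\F^s$. We work in
\[
V=K_\R^{2r}=\bigoplus_{j=1}^s\F^{2r},\qquad \ip{x}{x'}=\mathrm{Re}\sum_jx_j^*x'_j,\qquad \dim_\R V=2rks=n .
\]
Define
\[
J_0=\begin{pmatrix}0&I_r\\-I_r&0\end{pmatrix},\qquad (Jx)_j=-J_0\bar x_j .
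\]
Then $J$ is an orthogonal complex structure, and
\[
\omega(x,x')=\ip{Jx}{x'}=\mathrm{Re}\sum_jx_j^TJ_0x_j' .
\]
So $V$ is a copy of the space $\R^n$ of the introduction.

The group $\mu_m$ acts on $V$ by isometries, and freely on $V\setminus\{0\}$. The group $\mathcal G=\Sp(2r,\F)^s$ of block diagonal matrices with $S_j^TJ_0S_j=J_0$ preserves $\omega$ and commutes with $\mu_m$. For $S\in\mathcal G$ we have $\|S^{-1}\|=\|S\|$. All matrices acting on $V$ below are block diagonal and $\F$-linear, and traces are taken over $\F$.

A vector $x\ne0$ is called \emph{$\theta$-balanced} if
\[
\big|\,s|x_j|^2/|x|^2-1\,\big|\le\theta\qquad\text{for }j=1,\dots,s .
\]

\subsection{Some matrix identities}
Let $\pp$ be the real vector space of block diagonal Hermitian matrices $H$ with $HJ=-JH$. Its inner product is $\ip{H}{H'}=\Tr(HH')$. Equivalently, each block is Hermitian and satisfies $H_j^TJ_0+J_0H_j=0$, that is,
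\[
H_j=\begin{pmatrix}A&A'\\ A'^*&-\bar A\end{pmatrix},\qquad A=A^*,\quad A'=A'^T .
\]
Each block contributes $r(kr+1)$ real dimensions. Fix an orthonormal basis $(E_i)$ of $\pp$. For a symmetric operator $\Gamma$ on $\pp$, put
\[
M(\Gamma)=\sum_{i,i'}\ip{\Gamma E_i}{E_{i'}}E_iE_{i'} .
\]
This map is linear and independent of the basis, and $M(N\otimes N)=N^2$. It therefore preserves the order $\preceq$. For $\Gamma\succeq0$ it agrees with the formula in~\eqref{eq:flow-intro}.

For $x\ne0$ and $e=x/|x|$, define
\[
P_x=\bigoplus_je_je_j^*,\qquad N_x=\sqrt{\frac s2}\,(P_x-P_{Jx}),\qquad \rho(x)=s\sum_j|e_j|^4 .
\]
Note that $\Tr P_x=1$, $P_x^2\preceq P_x$, $\|P_x\|\ge1/s$ and $P_{Jx}=JP_xJ^{-1}$. Also $P_{\zeta x}=P_x$.

\begin{lemma}\label{lem:algebra}
Let $x\ne0$ and $e=x/|x|$.
\begin{enumerate}
\item[(a)] $M(I)=\frac{kr+1}2\,I$.
\item[(b)] $N_x\in\pp$, and $\ip{H}{N_x}=\sqrt{2s}\,\ip{He}{e}$ for all $H\in\pp$. Moreover $|N_x|^2=\rho(x)\in[1,s]$.
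\item[(c)] If $x$ is $\theta$-balanced with $\theta\le1$, then $\rho(x)\le1+\theta^2$ and $N_x^2\preceq P_x+P_{Jx}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Each block of $M(I)$ commutes with the unitary matrices in $\Sp(2r,\F)$. These act transitively on the unit sphere of $\F^{2r}$, so the block is scalar. Its trace is $r(kr+1)$.

(b) We have $JN_xJ^{-1}=-N_x$, so $N_x\in\pp$. The second assertion follows from $\ip{HJe}{Je}=-\ip{He}{e}$. Since $J_0$ is antisymmetric, $e_j^*(Je)_j=0$. Hence the $j$-th block of $N_x^2$ equals $\frac s2|e_j|^2$ times the $j$-th block of $P_x+P_{Jx}$. Taking traces gives $|N_x|^2=\rho(x)$. Finally $\rho(x)\le s$, and
\[
\rho(x)=1+\frac1s\sum_j\big(s|e_j|^2-1\big)^2\ge1 .
\]

(c) This follows from the last formula and the expression for the blocks of $N_x^2$.
\end{proof}

\subsection{The It\^o formula for length}
Let $B_t=\sum_iB^i_tE_i$ be a standard Wiener process in $\pp$, and put $\nu=2s/n^2$. Given a bounded progressively measurable process $\Gamma_t\succeq0$, consider
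\begin{equation}\label{eq:flow}
\ud S_t=\Big(\sqrt\nu\,\Gamma_t^{1/2}\ud B_t+\frac\nu2M(\Gamma_t)\,\ud t\Big)S_t,\qquad S_0=I .
\end{equation}

\begin{lemma}\label{lem:ito}
A solution of~\eqref{eq:flow} stays in $\mathcal G$. For $x\ne0$, write $x_t=S_tx$ and $e_t=x_t/|x_t|$. Then
\[
\ud u(x_t)=\ip{\Gamma_t^{1/2}N_{x_t}}{\ud B_t}+b_t\,\ud t ,
\]
where the variance rate $a_t$ and the drift $b_t$ are
\begin{equation}\label{eq:ab}
a_t=\ip{\Gamma_tN_{x_t}}{N_{x_t}},\qquad b_t=\frac{\ip{M(\Gamma_t)e_t}{e_t}}{kr}-\frac{a_t}n .
\end{equation}
If $\Gamma_t\preceq I$, then $a_t\le s$ and $b_t\le1$.
\end{lemma}

\begin{proof}
Put $H_i=\Gamma_t^{1/2}E_i$ and $M=\sum_iH_i^2$. In each block, $H_i^TJ_0=-J_0H_i$. Hence $M^TJ_0=J_0M$ and $\sum_iH_i^TJ_0H_i=-J_0M$. It\^o's formula then gives $\ud(S_t^TJ_0S_t)=0$.

Next,
\[
\ud|x_t|^2=2\sqrt\nu\sum_i\ip{H_ix_t}{x_t}\,\ud B^i_t+2\nu\ip{Mx_t}{x_t}\,\ud t .
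\]
Since $u=\frac n2\log|x|^2-n\log R$, we obtain
\[
\ud u(x_t)=n\sqrt\nu\sum_i\ip{H_ie_t}{e_t}\,\ud B_t^i+n\nu\Big(\ip{Me_t}{e_t}-\sum_i\ip{H_ie_t}{e_t}^2\Big)\ud t .
\]
Now use Lemma~\ref{lem:algebra}(b), together with $n\sqrt\nu=\sqrt{2s}$ and $n\nu=1/(kr)$. The final bounds follow from Lemma~\ref{lem:algebra}(a) and (b).
\end{proof}

For $m=2$ and $\Gamma=I-(1-2/\beta)N_{x_t}\otimes N_{x_t}$, we find $a_t=2/\beta$ and $\ip{M(\Gamma)e_t}{e_t}=g/2+1/\beta$. Thus $b_t=1/2$, which is equation~\eqref{eq:toy}.

\section{Proof of Theorem~\ref{thm:main}: the flow}\label{sec:flow}
The proof of Theorem~\ref{thm:main} has two parts. In this section we show that the flow removes all short vectors from any lattice that satisfies two conditions. In Section~\ref{sec:initial} we find such a lattice.

We begin with a scalar function $U(t,u)$ that measures the danger posed at time $t$ by a vector $x$ with $u(x)=u$. It determines the weights $c_v$ and a matrix $\Phi_t$. We then prove three estimates, valid while $\|\Phi_t\|\le r$. The drift of each vector is close to $1/2$, the function $U$ is a supermartingale along each vector, and $\Phi_t$ has small quadratic variation.

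\subsection{The weight function}
Let
\[
f(w)=\frac{e^{-w}}{\cosh(w/4)},\qquad \eps(t)=\Big(1+\frac{T-t}{32}\Big)^{-2},\qquad 0\le t\le T .
\]
Then
\begin{equation}\label{eq:eps}
T^{-2}\le\eps\le1=\eps(T),\qquad 0\le\frac{\eps'}{\eps}\le\frac1{16},\qquad\int_0^T\eps\,\ud t\le32 .
\end{equation}
Define $\ell(t)$ by $\ell(0)=\ell_0$ and $\ell'=-128\,\eps-5\delta^2$. Since $\delta^2T=o(1)$,
\begin{equation}\label{eq:ell}
\ell(T)\ge\ell_0-4097 .
\end{equation}
With $\xi$ a standard Gaussian variable, put
\[
\psi(t,u)=\E f\Big(u-\ell(t)+\frac{T-t}2+\sqrt{T-t}\,\xi\Big).
\]

\begin{lemma}\label{lem:psi}
The function $\psi$ is positive and satisfies
\begin{gather}
\psi_t+\Big(\frac12+\ell'\Big)\psi_u+\frac12\psi_{uu}=0,\label{eq:heat}\\
\frac34\psi\le-\psi_u\le\frac54\psi,\qquad\frac12\psi\le\psi_{uu}\le\frac{25}{16}\psi,\label{eq:psi-der}\\
\int_\R\psi(0,u)e^u\,\ud u=4\pi e^{\ell_0},\qquad\psi(0,u)\le2e^{-\frac34(u-\ell_0)-\frac{3}{32}T}.\label{eq:psi-zero}
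\end{gather}
\end{lemma}

\begin{proof}
Equation~\eqref{eq:heat} is the backward heat equation with a drift. We have
\[
-\frac{f'}f=1+\frac14\tanh\frac w4,\qquad \frac{f''}f=\Big(\frac{f'}f\Big)^2-\frac1{16\cosh^2(w/4)} .
\]
So $f$ satisfies the inequalities~\eqref{eq:psi-der}. They are linear, and hence pass to $\psi$. For~\eqref{eq:psi-zero}, use $\int f(w)e^w\,\ud w=4\pi$, the bound $f(w)\le2e^{-3w/4}$, and $\E e^{\lambda\xi}=e^{\lambda^2/2}$.
\end{proof}

The function $\psi$ alone grows too slowly as $u$ decreases to exclude short vectors. We steepen it with a truncated geometric series:
\begin{equation}\label{eq:U}
F(y)=y+y^2+\dots+y^q,\qquad U(t,u)=\frac{F\big(\eps(t)\psi(t,u)\big)}{\eps(t)} .
\end{equation}

\begin{lemma}\label{lem:F}
For $y>0$,
\[
yF'\le qF,\qquad yF''\le2FF',\qquad 0\le F'-\frac Fy\le\min(1,F)\,F' .
\]
Moreover $F(y)\le2y$ for $y\le1/2$, and $F(2)>n$.
\end{lemma}

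\begin{proof}
The polynomial $FF'=\frac12(F^2)'$ has nonnegative coefficients. For $2\le j\le q$, its coefficient of $y^{j-1}$ is $j(j-1)/2$. The corresponding coefficients of $yF''$ and of $F'-F/y$ are $j(j-1)$ and $j-1$, and these two polynomials have no other terms. This proves $yF''\le2FF'$ and $0\le F'-F/y\le FF'$. The remaining assertions are immediate.
\end{proof}

\subsection{Definition of the flow}
Let $\Lambda\subset V$ be a symplectic lattice that is invariant under $\mu_m$. Let $\VV$ be a set of representatives for the $\mu_m$-orbits in the finite set
\[
\{v\in\Lambda:0<|v|\le Re^{2\eta}\}.
\]
For $v\in\VV$, $t\in[0,T]$ and an invertible matrix $S$, define
\begin{equation}\label{eq:weights}
U_v=U\big(t,u(Sv)\big),\qquad c_v=32\,\eps(t)\,U_v ,
\end{equation}
and set
\begin{equation}\label{eq:gamma}
G=\sum_{v\in\VV}c_v\,N_{Sv}\otimes N_{Sv},\qquad\Gamma=(I+G)^{-1},\qquad\Phi=\sum_{v\in\VV}U_vP_v .
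\end{equation}
The matrices $P_v$ in $\Phi$ use the initial directions and do not depend on $S$.

Let $S_t$ solve~\eqref{eq:flow} with $\Gamma_t=\Gamma(t,S_t)$, and write $\Phi_t=\Phi(t,S_t)$. The solution exists on $[0,T]$ by Proposition~\ref{prop:wellposed} below. We write $a_v$ and $b_v$ for the coefficients~\eqref{eq:ab} with $x=v$, and put $\rho_v=\rho(S_tv)$.

\begin{theorem}\label{thm:flow}
Assume that
\begin{equation}\label{eq:hyp}
\text{every $v\in\VV$ is $\delta$-balanced},\qquad\text{and}\qquad\|\Phi_0\|\le r/2 .
\end{equation}
Then, with probability $1-o(1)$, every nonzero $v\in\Lambda$ satisfies
\[
u(S_Tv)\ge\ell_0-4098 .
\]
\end{theorem}

We assume~\eqref{eq:hyp} for the rest of this section. With $\inf\emptyset=\infty$, define the stopping times
\[
\tau_\Phi=\inf\{t\le T:\|\Phi_t\|\ge r\},\qquad\tau_S=\inf\{t\le T:\|S_t\|\ge e^\eta\},
\]
and let $\tau=\tau_\Phi\wedge\tau_S\wedge T$.

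\subsection{The mean curvature drift}
The first estimate says that damping the normal noise for all vectors of $\VV$ takes little away from the drift of any one of them.

\begin{lemma}\label{lem:drift}
For $t\le\tau$ and $v\in\VV$,
\[
1\le\rho_v\le1+4\delta^2,\qquad a_v\le\frac{\rho_v}{1+c_v},\qquad b_v\ge\frac12-128\,\eps(t).
\]
\end{lemma}

\begin{proof}
Since $\|S_t^{\pm1}\|\le e^\eta$, the ratios $|v_j|^2/|v|^2$ change under $S_t$ by factors between $e^{-4\eta}$ and $e^{4\eta}$. As $\eta=o(\delta)$, the vector $S_tv$ is $2\delta$-balanced. Lemma~\ref{lem:algebra} gives the bounds on $\rho_v$.

Write $N=N_{S_tv}$. From $G\succeq c_vN\otimes N$ we get $\Gamma\preceq(I+c_vN\otimes N)^{-1}$. Therefore
\[
a_v\le\frac{\rho_v}{1+c_v\rho_v}\le\frac{\rho_v}{1+c_v}.
\]

For the drift, note that $\Gamma\succeq I-G$. Hence
\[
M(\Gamma)\succeq\frac{kr+1}2\,I-\sum_{w\in\VV}c_wN_{S_tw}^2 .
\]
We have $P_{S_tw}=|w|^2|S_tw|^{-2}\,S_tP_wS_t^*$. By Lemma~\ref{lem:algebra}(c),
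\[
\Big\|\sum_wc_wN_{S_tw}^2\Big\|\le2\Big\|\sum_wc_wP_{S_tw}\Big\|\le2e^{4\eta}\cdot32\,\eps\,\|\Phi_t\|\le128\,\eps\,r .
\]
Insert this in~\eqref{eq:ab}. Since $a_v/n\le s/n=1/(2kr)$, we obtain $b_v\ge\frac12-128\,\eps/k$.
\end{proof}

\subsection{Evolution of the weights}
For a function $h(t,u)$, let
\[
\mathcal D_vh=h_t+b_vh_u+\tfrac12a_vh_{uu},
\]
evaluated at $(t,u(S_tv))$. This is the drift of the process $h(t,u(S_tv))$.

\begin{lemma}\label{lem:super}
For $t\le\tau$ and $v\in\VV$, we have $\mathcal D_vU\le0$.
\end{lemma}

\begin{proof}
Put $y=\eps\psi$ and $\alpha=a_v/\rho_v$, and evaluate $F$ and its derivatives at $y$. Then $c_v=32F$, and Lemma~\ref{lem:drift} gives $\alpha\le(1+32F)^{-1}$. It follows that
\begin{equation}\label{eq:alpha}
32\,\alpha F\le1-\alpha,\qquad\min(1,F)\le2(1-\alpha).
\end{equation}

By~\eqref{eq:heat},
\[
\mathcal D_v\psi=\Big(b_v-\frac12-\ell'\Big)\psi_u+\frac{a_v-1}2\,\psi_{uu}.
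\]
Here $b_v-\frac12-\ell'\ge5\delta^2$, and $a_v-1\le4\delta^2-(1-\alpha)$. By~\eqref{eq:psi-der} we have $\psi_u<0$ and $2\psi_{uu}\le5|\psi_u|$. So the terms containing $\delta^2$ have a nonpositive sum, and
\begin{equation}\label{eq:Dpsi}
\mathcal D_v\psi\le-\frac{1-\alpha}2\,\psi_{uu}\le-\frac{1-\alpha}4\,\psi .
\end{equation}

The chain rule gives
\begin{equation}\label{eq:DU}
\mathcal D_vU=F'\,\mathcal D_v\psi+\frac{a_v}2\,\eps F''\psi_u^2+\frac{\eps'}\eps\,\psi\Big(F'-\frac Fy\Big).
\end{equation}
For the second term, use $a_v\le2\alpha$, $\psi_u^2\le2\psi^2$, Lemma~\ref{lem:F} and~\eqref{eq:alpha}:
\[
\frac{a_v}2\,\eps F''\psi_u^2\le2\alpha\psi\,yF''\le4\alpha F\,\psi F'\le\frac{1-\alpha}8\,\psi F' .
\]
For the third term, use~\eqref{eq:eps}, Lemma~\ref{lem:F} and~\eqref{eq:alpha}:
\[
\frac{\eps'}\eps\,\psi\Big(F'-\frac Fy\Big)\le\frac1{16}\min(1,F)\,\psi F'\le\frac{1-\alpha}8\,\psi F' .
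\]
By~\eqref{eq:Dpsi}, the first term of~\eqref{eq:DU} absorbs both.
\end{proof}

\subsection{Evolution of the matrix $\Phi_t$}
Let $U_v'$ denote the $u$-derivative of $U$ at $(t,u(S_tv))$. By Lemma~\ref{lem:ito},
\begin{equation}\label{eq:dPhi}
\ud\Phi_t=\sum_v(\mathcal D_vU)P_v\,\ud t+\sum_iX_i\,\ud B_t^i,\qquad X_i=\sum_vU_v'\,\ip{\Gamma^{1/2}N_{S_tv}}{E_i}\,P_v .
\end{equation}
For $t\le\tau$, the drift is negative semidefinite by Lemma~\ref{lem:super}. The next lemma bounds the noise. It needs no information about the angles between the vectors of $\VV$.

\begin{lemma}\label{lem:qv}
For all $t\le T$, we have $\sum_iX_i^2\preceq q^2T^2\,\Phi_t$.
\end{lemma}

\begin{proof}
Let $A$ be the real matrix with entries $A_{iv}=\sqrt{c_v}\,\ip{\Gamma^{1/2}N_{S_tv}}{E_i}$. In the basis $(E_i)$,
\[
AA^T=\Gamma^{1/2}G\,\Gamma^{1/2}=I-\Gamma\preceq I .
\]
Hence $\sum_i|\sum_vA_{iv}z_v|^2\le\sum_v|z_v|^2$ for any vectors $z_v\in V$. Given $z\in V$, take $z_v=c_v^{-1/2}U_v'P_vz$. Since $P_v^2\preceq P_v$, this yields
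\[
\sum_i|X_iz|^2\le\sum_v\frac{(U_v')^2}{c_v}\,\ip{P_vz}{z}.
\]
By~\eqref{eq:psi-der} and Lemma~\ref{lem:F}, we have $|U_v'|\le\frac54\psi F'\le2qU_v$. Therefore
\[
\frac{(U_v')^2}{c_v}\le\frac{q^2U_v}{8\eps}\le q^2T^2U_v .\qedhere
\]
\end{proof}

In Section~\ref{sec:wellposed} we deduce from these lemmas that $\tau_\Phi=\tau_S=\infty$ with probability $1-o(1)$. This is Proposition~\ref{prop:wellposed}.

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Suppose that $\tau_\Phi=\tau_S=\infty$.

If $v\in\Lambda$ and $|v|>Re^{2\eta}$, then $|S_Tv|>Re^\eta$. So $u(S_Tv)>n\eta>\ell_0$.

Every other nonzero $v\in\Lambda$ has a representative in $\VV$, and the two have the same length after applying $S_T$. For $v\in\VV$,
\[
F\big(f(u(S_Tv)-\ell(T))\big)=U_v\le\frac{\|\Phi_T\|}{\|P_v\|}\le rs<n<F(2).
\]
Thus $f(u(S_Tv)-\ell(T))<2<f(-1)$. Since $f$ is decreasing, $u(S_Tv)>\ell(T)-1$. Now apply~\eqref{eq:ell}.
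\end{proof}

\section{Proof of Theorem~\ref{thm:main}: the initial lattice}\label{sec:initial}
We now find a lattice that satisfies~\eqref{eq:hyp} by averaging over a torus. The balance condition needs only a first moment. The bound on $\|\Phi_0\|$ needs a second moment as well. A crude one suffices, because $T$ is so large that each lattice vector outside a small ball has a tiny initial weight.

\subsection{A torus of symplectic lattices}
Let $W=K_\R^r$. It has real dimension $g$, and $V=W\oplus W$. Define the pairing $(z,w)=\mathrm{Re}\sum_jz_j^Tw_j$ on $W$, so that
\[
\omega\big((z,w),(z',w')\big)=(z,w')-(z',w).
\]
Let $L=\OO^r\subset W$, and let $L^\sharp$ be its dual lattice for this pairing. Then $L^\sharp=(\OO^\sharp)^r$ for an $\OO$-module $\OO^\sharp\subset K_\R$, and $\covol(L)\,\covol(L^\sharp)=1$.

We need three elementary facts.
\begin{enumerate}
\item[(i)] Nonzero vectors of $L$ have length at least $1$, because a nonzero algebraic integer has a conjugate of modulus at least $1$.
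\item[(ii)] The powers of $\zeta$ give a basis of $L$ consisting of vectors of length $\sqrt s$. So $L$ has a fundamental cell of diameter at most $g\sqrt s\le n^{3/2}$.
\item[(iii)] Nonzero vectors of $L^\sharp$ have length at least $s^{-1/2}$, because each of them pairs to a nonzero integer with one of these basis vectors.
\end{enumerate}

Put $h=n^{-4}$. For a symmetric $r\times r$ matrix $X$ over $K_\R$, define
\[
\Lambda_X=\big\{\big(h^{-1}(\ba+X\bb),\,h\bb\big):\ba\in L^\sharp,\ \bb\in L\big\}.
\]
This lattice is invariant under $\mu_m$. Since $X$ is symmetric, the form $\omega$ on it equals $(\ba,\bb')-(\ba',\bb)$, so the lattice is symplectic. It depends only on the class of $X$ in the torus
\[
\mathbb T=\Sym_r(K_\R)/\Sym_r(\OO^\sharp).
\]
We choose $X$ uniformly in $\mathbb T$.

\subsection{Mean and variance}
For a function $\chi$ on $V$, write $\widehat\chi(X)=\sum_{0\ne v\in\Lambda_X}\chi(v)$. If $\chi\ge0$, call a measurable function $\chi^+\geq 0$ a \emph{majorant} of $\chi$ if $\chi(x')\le\chi^+(x)$ whenever $|x-x'|\le n^{-5/2}$.

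\begin{lemma}\label{lem:moments}
Let $\chi$ be a bounded measurable function supported in $\{|x|\le\sqrt n\}$.
\begin{enumerate}
\item[(a)] If $\chi\ge0$ has a majorant $\chi^+$, then $\E\widehat\chi\le\int_V\chi^+$.
\item[(b)] If $\chi$ takes values in a Euclidean space and $|\chi|^2$ has a majorant $\chi^+$, then
\[
\E|\widehat\chi-\E\widehat\chi|^2\le2n^{5d}\int_V\chi^+ .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By (iii), distinct points of $h^{-1}L^\sharp$ are more than $2\sqrt n$ apart. So the vectors with $\bb=0$ do not contribute to $\widehat\chi$. For $\bb\ne0$, define a function on $W/L^\sharp$ by
\[
\chi_\bb(z)=\sum_{\ba\in L^\sharp}\chi\big(h^{-1}(\ba+z),h\bb\big).
\]
For each $z$, this sum has at most one nonzero term. We have $\widehat\chi(X)=\sum_{\bb\ne0}\chi_\bb(X\bb)$, and only the $\bb$ with $|\bb|\le n^{9/2}$ contribute.

Every block $\bb_j\in\F^r$ of $\bb\ne0$ is nonzero. Hence $X\mapsto X\bb$ is a surjective homomorphism $\mathbb T\to W/L^\sharp$, and $X\bb$ is uniformly distributed. It follows that
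\begin{align}
\E\chi_\bb(X\bb)&=\covol(hL)\int_W\chi(z,h\bb)\,\ud z,\label{eq:m1}\\
\E|\chi_\bb(X\bb)|^2&=\covol(hL)\int_W|\chi(z,h\bb)|^2\,\ud z.\label{eq:m2}
\end{align}
By (ii), the lattice $hL$ has a fundamental cell of diameter at most $n^{-5/2}$. Summing~\eqref{eq:m1} over $\bb$ and comparing each term with an integral over a cell proves (a). In the same way, the sum of~\eqref{eq:m2} over $\bb$ is at most $\int_V\chi^+$ in case (b).

For (b), expand $\chi_\bb(z)=\sum_{\bp\in L}\gamma(\bp,\bb)e^{2\pi i(\bp,z)}$ in $L^2$. Then
\[
\widehat\chi-\E\widehat\chi=\sum_{\bp\ne0,\ 0<|\bb|\le n^{9/2}}\gamma(\bp,\bb)\,e^{2\pi i(\bp,X\bb)} .
\]
Two pairs $(\bp,\bb)$ and $(\bp',\bb')$ give the same character of $\mathbb T$ exactly when
\[
\bp\bb^T+\bb\bp^T=\bp'\bb'^T+\bb'\bp'^T
\]
as matrices over $K$. This says that two products of nonzero linear forms over $K$ are equal. By unique factorization, $\bb'\in K\bb\cup K\bp$, and $\bb'$ determines $\bp'$.

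A line over $K$ spans a real subspace of $W$ of dimension $d$. By (i) and a volume comparison, it contains at most $(1+2n^{9/2})^d\le n^{5d}$ points of $L$ of length at most $n^{9/2}$. So each character occurs at most $2n^{5d}$ times in the sum. The Cauchy--Schwarz inequality and Parseval's identity give
\[
\E|\widehat\chi-\E\widehat\chi|^2\le2n^{5d}\sum_{\bp,\bb}|\gamma(\bp,\bb)|^2=2n^{5d}\sum_{\bb\ne0}\E|\chi_\bb(X\bb)|^2 .\qedhere
\]
\end{proof}

\subsection{Choice of the lattice}

\begin{theorem}\label{thm:initial}
With probability at least $1/2$, the lattice $\Lambda_X$ satisfies~\eqref{eq:hyp}.
\end{theorem}

\begin{proof}
Let $\Omega=\{x:-3<u(x)\le2n\eta\}$. It lies in the shell $1/4\le|x|\le\sqrt n$. If $x'\in\Omega$ and $|x-x'|\le n^{-5/2}$, then
\begin{equation}\label{eq:close}
|u(x)-u(x')|\le\frac12,\qquad\Big|\frac x{|x|}-\frac{x'}{|x'|}\Big|\le n^{-2},\qquad\|P_x-P_{x'}\|\le2n^{-2}.
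\end{equation}
In polar coordinates, Lebesgue measure on $V$ is $e^u\,\ud u$ times the uniform probability measure on the unit sphere.

\emph{Very short vectors.} The ball of radius $Re^{-3/n}+n^{-5/2}$ has volume $e^{-3}+o(1)$. By Lemma~\ref{lem:moments}(a), the probability that $\Lambda_X$ has a nonzero vector with $u(v)\le-3$ is less than $1/10$.

\emph{Unbalanced vectors.} Consider the set of points of $\Omega$ that are not $\delta$-balanced. By~\eqref{eq:close}, its indicator has as a majorant the indicator of the set of $x$ with $u(x)\le2n\eta+1$ that are not $\delta/2$-balanced.

Each block of $V$ has real dimension $n/s$. Write a uniform unit vector as a normalized Gaussian vector, and apply Bernstein's inequality for $\chi^2$ variables~\cite[Chapter 2]{Vershynin} to each block and to the whole vector. The probability that it is not $\delta/2$-balanced is at most $4s\exp(-c_1\delta^2n/s)$, with $c_1>0$ universal. Since $\delta^2n/s\ge n^{3/4}$, the majorant has integral at most
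\[
4s\exp\big(2n^{2/3}+1-c_1n^{3/4}\big)=o(1).
\]
So with probability $1-o(1)$, every vector of $\Lambda_X\cap\Omega$ is $\delta$-balanced.

\emph{The matrix $\Phi_0$.} By~\eqref{eq:psi-zero} and $\ell_0\le3\log n$,
\begin{equation}\label{eq:small}
\psi(0,u(x))\le e^{-T/12}\qquad\text{for }x\in\Omega .
\end{equation}
In particular $U(0,u(x))\le2\psi(0,u(x))$ on $\Omega$, by Lemma~\ref{lem:F}. Define the matrix-valued function
\[
\chi(x)=\mathbf 1_\Omega(x)\,\psi(0,u(x))\,P_x .
\]
Each $\mu_m$-orbit has $m$ points. So if $\Lambda_X$ has no very short vectors, then
\begin{equation}\label{eq:Phi0}
0\preceq\Phi_0\preceq\frac2m\,\widehat\chi(X).
\end{equation}

Fix a unit vector $z\in V$. By~\eqref{eq:psi-der} and~\eqref{eq:close}, the function $\ip{\chi(x)z}{z}$ has the majorant
\[
2\psi(0,u(x))\big(\ip{P_xz}{z}+2n^{-2}\big).
\]
The average of $P_x$ over the unit sphere is $(2rs)^{-1}I\preceq(2/n)I$. Lemma~\ref{lem:moments}(a) and~\eqref{eq:psi-zero} therefore give
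\[
\|\E\widehat\chi\|\le2\cdot\frac3n\cdot4\pi e^{\ell_0}\le\frac{80\,e^{\ell_0}}n .
\]

By~\eqref{eq:small} and $|P_x|\le1$, the function $|\chi|^2$ has the majorant $2e^{-T/12}\psi(0,u(x))$. Since $d\log n=o(T)$, Lemma~\ref{lem:moments}(b) gives
\[
\E|\widehat\chi-\E\widehat\chi|^2\le16\pi\,n^{5d}e^{\ell_0-T/12}=o(1).
\]
Hence $\|\widehat\chi\|\le80e^{\ell_0}/n+1$ with probability $1-o(1)$. On this event, and in the absence of very short vectors, \eqref{eq:Phi0} and~\eqref{eq:param} give
\[
\|\Phi_0\|\le\frac{160\,n}{1000\,d}+1=0.32\,r+1\le\frac r2 .
\]
The three exceptional events have total probability at most $1/10+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For large $n$, Theorem~\ref{thm:initial} provides a $\mu_m$-invariant symplectic lattice $\Lambda$ that satisfies~\eqref{eq:hyp}. Since $S_T\in\mathcal G$, the lattice $S_T\Lambda$ is symplectic. By Theorem~\ref{thm:flow} and~\eqref{eq:density}, with positive probability
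\[
\Delta(S_T\Lambda)\ge4^{-g}e^{\ell_0-4098}=\frac{e^{-4098}}{250}\cdot\frac m{\varphi(m)}\,g^2\,4^{-g}.
\]
Only finitely many pairs $(g,m)$ remain. They are covered by decreasing $c$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:loglog}]
Let $m$ be the largest product of the first several primes that is at most $x^{1/20}$. For large $x$ the next such product is at most $m^2$, so $m\ge x^{1/40}$. By the estimates of Mertens and Chebyshev, $m/\varphi(m)\ge c_2\log\log x$ for a universal $c_2>0$. The interval $[x,x+x^{1/20}]$ contains a multiple $g$ of $\varphi(m)$, and Theorem~\ref{thm:main} applies to this $g$.
\end{proof}

\section{Well-posedness and stopping times}\label{sec:wellposed}
It remains to show that the flow of Section~\ref{sec:flow} exists, and that it is unlikely to be stopped before time $T$. Lemmas~\ref{lem:drift} and~\ref{lem:super} are used here only up to the stopping time $\tau$.

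\begin{proposition}\label{prop:wellposed}
Equation~\eqref{eq:flow}, with $\Gamma_t=\Gamma(t,S_t)$ given by~\eqref{eq:gamma}, has a unique strong solution on $[0,T]$. If~\eqref{eq:hyp} holds, then $\PP[\tau_\Phi=\tau_S=\infty]=1-o(1)$.
\end{proposition}

We treat the two stopping times separately.

\begin{lemma}\label{lem:tauS}
$\PP[\tau_S\le T]=o(1)$.
\end{lemma}

\begin{lemma}\label{lem:tauPhi}
If~\eqref{eq:hyp} holds, then $\PP[\tau_\Phi\le\tau_S\wedge T]=o(1)$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:wellposed}]
The set $\VV$ is finite and $\Gamma$ is positive definite. So the coefficients of~\eqref{eq:flow} are continuous in $(t,S)$ and locally Lipschitz in $S$, on the open set of invertible block diagonal matrices. There is therefore a unique strong solution up to the exit time from all compact subsets of this set.

Since $0\prec\Gamma\preceq I$, the coefficients grow at most linearly in $S$, and $\|S_t\|$ cannot blow up in finite time. By Lemma~\ref{lem:ito} we have $S_t\in\mathcal G$, so $\|S_t^{-1}\|=\|S_t\|$ cannot blow up either. The solution thus exists on $[0,T]$.

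The second assertion follows from Lemmas~\ref{lem:tauS} and~\ref{lem:tauPhi}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tauS}]
Let $x\in V$ be a unit vector. By Lemma~\ref{lem:ito}, for $t\le T$ we have
\[
n\log|S_tx|\le T+\mathcal M_t ,
\]
where $\mathcal M$ is a continuous martingale with $\mathcal M_0=0$ and quadratic variation at most $sT$. Since $T\le n\eta/4$, the exponential martingale inequality~\cite[Chapter IV]{RY} gives
\[
\PP\Big[\sup_{t\le T}|S_tx|\ge e^{\eta/2}\Big]\le\PP\Big[\sup_{t\le T}\mathcal M_t\ge\frac{n\eta}4\Big]\le\exp\Big(-\frac{n^2\eta^2}{32\,sT}\Big)\le\exp\Big(-\frac{n^{7/6}}{32}\Big).
\]
The unit sphere of $V$ has an $\eta/4$-net with at most $(12/\eta)^n=e^{O(n\log n)}$ points. With probability $1-o(1)$, we have $|S_tx|<e^{\eta/2}$ for all $t\le T$ and all $x$ in the net. On this event,
\[
\|S_t\|\le\frac{e^{\eta/2}}{1-\eta/4}<e^\eta\qquad\text{for all }t\le T.\qedhere
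\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tauPhi}]
Let $A$ and $X$ be Hermitian matrices, and work in an eigenbasis of $A$ with eigenvalues $\lambda_j$. The logarithmic mean is at most the arithmetic mean, so
\begin{equation}\label{eq:trexp}
\frac{\ud^2}{\ud y^2}\Big|_{y=0}\Tr\,e^{A+yX}=\sum_{j,j'}|X_{jj'}|^2\int_0^1e^{w\lambda_j+(1-w)\lambda_{j'}}\,\ud w\le\Tr(e^AX^2).
\end{equation}

Put $\theta=1/(2q^2T^3)$ and $Y_t=\Tr\,e^{\theta\Phi_t}$. Apply It\^o's formula to~\eqref{eq:dPhi}, and use~\eqref{eq:trexp} together with Lemmas~\ref{lem:super} and~\ref{lem:qv}. For $t\le\tau$, the drift of $Y_t$ is at most
\[
\theta\sum_v(\mathcal D_vU)\,\Tr\big(e^{\theta\Phi_t}P_v\big)+\frac{\theta^2}2\Tr\Big(e^{\theta\Phi_t}\sum_iX_i^2\Big)\le\frac{\theta^2q^2T^2r}2\,Y_t=\frac{\theta r}{4T}\,Y_t .
\]
Thus $e^{-\theta rt/(4T)}Y_t$, stopped at $\tau$, is a nonnegative supermartingale.

The matrix $\Phi_0$ has at most $n$ eigenvalues, and each is at most $r/2$. Hence
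\[
\E Y_\tau\le e^{\theta r/4}Y_0\le n\,e^{3\theta r/4}.
\]
On the event $\tau_\Phi\le\tau_S\wedge T$ we have $Y_\tau\ge e^{\theta r}$. Markov's inequality gives
\[
\PP[\tau_\Phi\le\tau_S\wedge T]\le n\exp\Big(-\frac r{8q^2T^3}\Big)=o(1),
\]
because $r\ge n^{19/20}/2$ and $T^3=n^{3/10}$.
\end{proof}

\end{document}
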